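\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hS}{\widehat S}
\newcommand{\rsc}{\rho_{\mathrm{sc}}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title{Beyond the sine kernel for random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sine kernel does not remember the geometry of a random band matrix, but the corrections to it do. We compute the unfolded two-point function of complex Gaussian band matrices of size $N$ to precision $N^{-3+O(\delta)}$, at fixed energies and at all separations in the bulk. Here $\delta$ is a small constant, and the band width $W$ and the side $L$ of the torus satisfy $L^{1-\delta}\le W\le L/(\log L)^3$. In this range we prove two predictions of mesoscopic physics: the Kravtsov--Mirlin correction to Wigner--Dyson statistics, and the Andreev--Altshuler formula, in which the oscillations of the two-point function are damped by the spectral determinant of the diffusion operator. The proof goes through Gaussian divisible ensembles.
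\end{abstract}

\maketitle

\section{Beyond the sine kernel}

A random band matrix describes a quantum particle in a disordered sample. The sample has a size, a dimension and a diffusion constant. When the band is wide enough, none of them appears in the limiting local statistics: two eigenvalues at a distance of $s$ mean spacings have the pair correlation
\begin{equation}\label{sine}
1-\frac{\sin^2\pi s}{\pi^2s^2}=1-\frac1{2\pi^2s^2}+\frac{\cos2\pi s}{2\pi^2s^2}.
\end{equation}
To find the sample in its spectrum, one has to look past this limit. Two questions come first:
\begin{itemize}
\item what is the leading correction to \eqref{sine} when $s$ is fixed, and
\item over how many spacings does the oscillating term survive?
\end{itemize}

Physicists answered both in the 1990s, in terms of the dimensionless conductance $g$. Kravtsov and Mirlin \cite{KM} predicted a correction proportional to $g^{-2}\sin^2\pi s$. Andreev and Altshuler \cite{AA} predicted that the oscillations last until $s$ is of order $g$, with an envelope given by the spectral determinant of the diffusion operator. Both derivations use the supersymmetric sigma model, whose link with band matrices is due to Fyodorov and Mirlin \cite{FM}. The review \cite{Mir} gives an account of this work.

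The limit \eqref{sine} itself is now well understood for band matrices; see \cite{BYY,SS,XYYY}, and \cite{YY,ER,DYYY} for essentially optimal band widths. Erd\H os and Knowles \cite{EK} proved the formulas of Altshuler and Shklovskii \cite{AS}, which describe the correlations after smoothing over many spacings. For Wigner matrices, subleading terms are also known after such smoothing \cite{HK,EKo}. Smoothing erases the oscillations, and the error terms in the universality theorems are much larger than $g^{-2}$. We know of no earlier proof of either prediction for a band matrix.

In this article we prove both for complex Gaussian band matrices whose width $W$ is at least $L^{1-\delta}$, where $L$ is the side of the sample (Theorem~\ref{main} and Corollary~\ref{cor}). The ratio $L/W$ tends to infinity and may be a power of $L$, so the motion across the sample is diffusive. The predictions are expected to hold for much narrower bands, which we do not reach.

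Our starting point is an idea of Edelman, Guionnet and P\'ech\'e \cite{EGP}. Add a GUE component to a matrix and condition on the matrix. The correlation kernel is then an explicit double integral. Locally it is the universal kernel, dilated by a random factor, and to first order this factor is a linear statistic of the conditioned matrix. In \cite{EGP}, the mean of that statistic gives a correction involving the kurtosis. We use its whole distribution. Its variance gives the Kravtsov--Mirlin term, and its characteristic function gives the Andreev--Altshuler determinant. The second step is a rigorous counterpart of a heuristic of Bogomolny and Keating \cite{BK}. A band matrix has no GUE component, so we finish by extrapolating the size of this component to zero.

\section{Discussion and examples}

\subsection{Preliminaries: The conductance}\label{band}
Let $f$ be a smooth, even, compactly supported probability density on $\mathbb R^d$, with $f(0)>0$ and $\int x_ix_jf(x)\,dx=2D\delta_{ij}$. The \emph{band matrix} of width $W$ is the complex Hermitian Gaussian matrix indexed by $(\mathbb Z/L\mathbb Z)^d$ whose entries have variances $S_{ab}$ proportional to $f((a-b)/W)$, with $\sum_bS_{ab}=1$. Here $a-b$ is represented in $(-L/2,L/2]^d$. The matrix has size $N=L^d$, and its limiting spectral density is $\rsc(x)=\sqrt{4-x^2}/(2\pi)$.

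\begin{definition}
The \emph{conductance} at the energy $E\in(-2,2)$ is
\[
g=8\pi^3D\,\rsc(E)^2\,L^{d-2}W^2 .
\]
For $d\le3$, the \emph{diffusion determinant} is
\[
\cP_d(u)=\prod_{k\in\mathbb Z^d\setminus\{0\}}\Bigl(1+\frac{u^2}{|k|^4}\Bigr)^{-1}.
\]
\end{definition}

\subsection*{Note}
Conventions for $g$ differ by constant factors. Ours is the decay rate of the slowest diffusion mode, measured in mean spacings.

\subsection{The two predictions}
The Andreev--Altshuler formula replaces \eqref{sine} by
\begin{equation}\label{AAf}
R_g(s)=1-\frac1{2\pi^2s^2}-\frac1{4\pi^2}\frac{d^2}{ds^2}\log\cP_d\Bigl(\frac sg\Bigr)+\frac{\cos2\pi s}{2\pi^2s^2}\,\cP_d\Bigl(\frac sg\Bigr).
\end{equation}
For fixed $s$, an expansion in $1/g$ gives the Kravtsov--Mirlin formula
\begin{equation}\label{KMf}
R_g(s)=1-\frac{\sin^2\pi s}{\pi^2s^2}+\frac{a_d}{\pi^2g^2}\sin^2\pi s+O(g^{-4}),\qquad a_d=\sum_{k\ne0}|k|^{-4}.
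\end{equation}
Both effects have size $g^{-2}$. We will prove \eqref{AAf} with an error $o(g^{-2})$, uniformly for $s=O(g)$.

\subsection{Example: A ring ($d=1$)}
Here $g$ is proportional to $W^2/L$ and $a_1=\pi^4/45$. The correction in \eqref{KMf} is $\pi^2\sin^2(\pi s)/(45g^2)$. The envelope has the closed form
\[
\cP_1(u)=\Bigl(\frac{v^2}{\cosh v-\cos v}\Bigr)^2,\qquad v=\pi\sqrt{2|u|}.
\]

\subsection{Example: Films and cubes ($d=2,3$)}
For $d=2$, the conductance is proportional to $W^2$ and $a_2\approx6.03$, so the leading correction does not depend on $L$. For $d=3$, it is proportional to $LW^2$ and $a_3\approx16.53$.

\section{Models and results}

Let $\mathbb T$ be a finite abelian group with $N$ elements. We write its characters as $e_q$, with $e_pe_q=e_{p+q}$ and $e_0=1$, and view them also as diagonal unitary matrices. We consider a Hermitian matrix $H=(H_{ab})_{a,b\in\mathbb T}$ such that:
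\begin{itemize}
\item the entries are centered and jointly Gaussian, with $\E H_{ab}H_{cd}=S_{ab}\delta_{ad}\delta_{bc}$;
\item $S_{ab}=S_{ba}\ge0$ depends only on $a-b$, and $\sum_bS_{ab}=1$.
\end{itemize}
Thus $S_{ab}=N^{-1}\sum_q\hS(q)e_q(a)e_{-q}(b)$, where the $\hS(q)$ are the eigenvalues of $S$ and $\hS(0)=1$. Fix $\delta>0$ and set $\Lambda=N^\delta$. We assume that
\begin{equation}\label{A12}
\sum_q|\hS(q)|\le\Lambda,\qquad \max_{q\neq0}|\hS(q)|\le1-\Lambda^{-1},
\end{equation}
and that
\begin{equation}\label{A3}
\Tr S\ge(\log N)^2 .
\end{equation}
In particular $S_{ab}\le\Lambda/N$ and $\Tr S\le\Lambda$.

Fix $\kappa\in(0,1)$ and let $I=[-2+\kappa,2-\kappa]$. We always write $x=2\cos\theta$ and $y=2\cos\theta'$, with $\theta,\theta'\in(0,\pi)$. Set $\Delta(u)=\prod_{q\ne0}(1-u\hS(q))$ and
\begin{equation}\label{defD}
\cD(x,y)=\frac{\Delta(1)^2\,|\Delta(e^{i(\theta+\theta')})|^2}{|\Delta(e^{i(\theta-\theta')})|^2\,|\Delta(e^{2i\theta})\Delta(e^{2i\theta'})|},\qquad
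\alpha(x,y)=\frac{\sin^2\frac{\theta+\theta'}2}{\sin\theta\sin\theta'} .
\end{equation}
A test function $\varphi=\varphi_N$ is \emph{admissible} if it is smooth, is supported in $I$ or $I^2$, and has derivatives of order $k$ bounded by $C_kN^k$ for each $k\ge0$. Such functions may vary on the scale of one spacing. Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $H$.

\begin{theorem}\label{main}
There are absolute constants $\delta_0,C_0>0$, with $4C_0\delta_0<1$, for which the following holds. Assume \eqref{A12} and \eqref{A3} with $\delta\le\delta_0$. There is a smooth function $\nu$ on $I$, satisfying
\begin{equation}\label{nu}
\partial_x^k(\nu-N\rsc)=O(\Lambda^{C_0(k+1)}/N)\qquad\text{for each }k\ge0,
\end{equation}
such that for all admissible test functions
\begin{align}
\E\sum_i\varphi(\lambda_i)&=\int\varphi\,\nu+O(N^{-5}),\label{one}\\
\E\sum_{i\ne j}\varphi(\lambda_i,\lambda_j)&=\iint\varphi\,R+O\bigl(N^{-1+C_0\delta}\|\varphi\|_{L^1}+N^{-5}\bigr).\label{two}
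\end{align}
Here, with $\cN$ a primitive of $\nu$,
\begin{equation}\label{defR}
R(x,y)=\nu(x)\nu(y)-\frac{2\alpha-1}{2\pi^2(x-y)^2}+\frac{\partial_x\partial_y\log\cD}{4\pi^2}
+\frac{\alpha^2\,\cD\,\cos2\pi(\cN(x)-\cN(y))}{2\pi^2(x-y)^2}.
\end{equation}
The implied constants do not depend on $\mathbb T$ or $S$.
\end{theorem}

\begin{corollary}\label{cor}
Let $H$ be the band matrix of Section~\ref{band}, with $d\le3$ and
\[
(\log L)^3\le L/W\le L^{\delta_0/3}.
\]
Fix $E$ in the interior of $I$, a function $\psi\in C_c^\infty(\mathbb R^2)$ and a constant $C$. As $L\to\infty$, uniformly in $|s_0|\le Cg$,
\[
\E\sum_{i\ne j}\psi\bigl(\cN(\lambda_i)-\cN(E),\,\cN(\lambda_j)-\cN(\lambda_i)-s_0\bigr)=\iint\psi(a,s-s_0)R_g(s)\,da\,ds+o(g^{-2}).
\]
\end{corollary}

\subsection*{Note}
By \eqref{one}, $\nu$ is the mean density of eigenvalues, and $\cN$ is the usual unfolding. There is no averaging over the energy $E$. For a test function on the scale of one spacing, the error in \eqref{two} is $O(N^{-3+C_0\delta})$.

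\subsection*{Note}
Theorem~\ref{main} also covers macroscopic separations, block band matrices, and the dimensions $d\ge4$, where the product $\cP_d$ diverges. Condition \eqref{A3} excludes the GUE, whose two-point function has further terms that oscillate with the mean energy.

\subsection*{Notation}
We write $\av A=N^{-1}\Tr A$, $G(z)=(z-H)^{-1}$, and $m(z)=\int\rsc(t)(z-t)^{-1}dt$, so that $z=m+1/m$ and $|m|<1$. The Frobenius norm is $\|\cdot\|_F$.

Multiplicative constants $c,C$ may depend on $\delta$ and $\kappa$. The symbol $O_*(a)$ means $O(\Lambda^{C}a)$ with an \emph{absolute} exponent $C$. Only finitely many such exponents occur, and $\delta_0$ is chosen small in terms of them. A quantity is \emph{negligible} if it is $O(N^{-K})$ for every $K$. An event is \emph{overwhelming} if its complement has negligible probability. We write $X\prec Y$ if $\{|X|\le N^\varepsilon Y\}$ is overwhelming for every $\varepsilon>0$.

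\section{Resolvents and the spectral determinant}

This section uses only \eqref{A12}, except in the proof of Corollary~\ref{cor}.

\subsection{Known results}
We need two estimates from the literature. The first is due to Bandeira and van Handel \cite[Theorem 3.1]{BvH}. An $N\times N$ matrix with independent centered real Gaussian entries has expected norm at most $(1+\varepsilon)(\sigma_1+\sigma_2)+C_\varepsilon\sigma_*\sqrt{\log N}$. Here $\sigma_1^2,\sigma_2^2$ are the largest row and column sums of the variances, and $\sigma_*^2$ is the largest variance. Apply this to the real and imaginary parts of the two triangular halves of $H$. Since $4\sqrt2<6$, Gaussian concentration shows that $\{\|H\|\le6\}$ is overwhelming.

The second is the local law of Erd\H os, Knowles, Yau and Yin \cite[Theorem 2.3]{EKYY}. Let $M=1/\max S_{ab}$. Let $\Gamma\ge1$ bound, for all nonreal $z$, the $\ell^\infty$ operator norm of $(1-m(z)^2S)^{-1}$ on vectors of mean zero. Then
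\[
\max_{a,b}|G_{ab}(z)-m(z)\delta_{ab}|\prec(M|\Im z|)^{-1/2},
\]
uniformly for $|\Re z|\le10$ and $N^\varepsilon\Gamma^4/M\le|\Im z|\le10$, for any fixed $\varepsilon>0$. By \eqref{A12}, we have $M\ge N/\Lambda$ and may take $\Gamma=1+\Lambda^2$. Therefore
\begin{equation}\label{local}
\av{G(z)e_q}-m(z)\delta_{q0}\prec\Lambda^{-9/2}\qquad\text{if }|\Re z|\le10,\ |\Im z|=\Lambda^{10}/N .
\end{equation}

We also record the Gaussian integration by parts formula $\E H_{ab}\Psi=S_{ab}\E\,\partial_{ba}\Psi$ in the form in which it is used. Here $\partial_{ab}=\partial/\partial H_{ab}$. Put $G_j=G(z_j)$ and define $Y_1,Y_2$ by
\begin{align}
z\av{Ge_q}&=\delta_{q0}+\sum_p\hS(p)\av{Ge_{-p}}\av{Ge_{p+q}}+Y_1,\label{I1}\\
z_1\av{G_1e_qG_2e_{-q}}&=\av{G_2}+\sum_p\hS(p)\av{G_1e_{-p}}\av{G_1e_qG_2e_{p-q}}\notag\\
&\qquad+\sum_p\hS(p)\av{G_1e_qG_2e_{-p}}\av{G_2e_{p-q}}+Y_2.\label{I2}
\end{align}
Let $B_1=Ge_q$, $B_2=G_1e_qG_2e_{-q}$ and $(\nabla\Psi)_{ab}=\partial_{ba}\Psi$, so that $\nabla\Tr(GA)=GAG$. From $zG=1+HG$ we get, for any polynomial $\Psi$ in resolvent entries,
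\begin{equation}\label{IBP}
\E[Y_j\Psi]=\E\,\mathcal V_j(\Psi),\qquad \mathcal V_j(\Psi)=\frac1N\sum_p\hS(p)\av{B_je_p(\nabla\Psi)e_{-p}} .
\end{equation}

\subsection{Linear statistics}
The covariance below is of a familiar type; compare \cite{AZ,LX}. We include the short proof because we need the error term.

\begin{lemma}\label{lin}
Suppose that $|\Im z|,|\Im z_1|,|\Im z_2|\ge\Lambda^{-70}$ and $|z_1|,|z_2|\le10$.
\begin{itemize}
\item[(i)] We have $\E\av{G(z)}=m(z)+O_*(N^{-2})$. Moreover $\av{G(z)e_q}=m(z)\delta_{q0}+O_*(1/N)$, with overwhelming probability and in every $L^p$.
\item[(ii)] The bilinear covariance satisfies
\[
\operatorname{Cov}(\Tr G_1,\Tr G_2)=\partial_{z_1}\partial_{z_2}\sum_{k\ge1}\frac{\Tr S^k}k\,m(z_1)^km(z_2)^k+O_*(1/N).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The matrix $H$ is a linear image of a standard Gaussian vector. As a map into $\|\cdot\|_F$, this linear map has norm at most $(\Lambda/N)^{1/2}$. Hence $\av{Ge_q}$ is an $O_*(1/N)$-Lipschitz function of that vector, and it concentrates on this scale. For $q\ne0$ its mean vanishes by translation invariance.

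Let $\mu=\E\av G$. The expectation of \eqref{I1} with $q=0$ gives $(\mu-m)(\mu-1/m)=O_*(N^{-2})$. Comparing imaginary parts gives $|\mu-1/m|\ge|\Im z|$, and (i) follows.

Write $m_j=m(z_j)$. Insert (i) in the expectation of \eqref{I2}. Since $1-|m_1m_2|\ge c\Lambda^{-70}$, we obtain for every $q$
\[
\E\av{G_1e_qG_2e_{-q}}=\frac{m_1m_2}{1-m_1m_2\hS(q)}+O_*(1/N).
\]
This holds on a slightly larger domain, so Cauchy's estimate allows us to differentiate it in $z_2$. Now use \eqref{I1} and \eqref{IBP} with $q=0$ and $\Psi=\Tr G_2-\E\Tr G_2$. By (i),
\[
(z_1-2m_1)\operatorname{Cov}(\Tr G_1,\Tr G_2)=-\partial_{z_2}\sum_p\hS(p)\,\E\av{G_1e_pG_2e_{-p}}+O_*(1/N).
\]
Since $m_1'=-m_1/(z_1-2m_1)$, this is (ii).
\end{proof}

\subsection{Asymptotics of the determinant}
Set $t_k=\Tr S^k-1=\sum_{q\ne0}\hS(q)^k$ and define
\begin{equation}\label{series}
\log\cD_\tau(x,y)=-2\sum_{k\ge1}\frac{(1-\tau)^kt_k}k(\sin k\theta-\sin k\theta')^2 .
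\end{equation}
Expanding the logarithms in \eqref{defD} shows that $\cD_0=\cD$.

\begin{lemma}\label{Dan}
The functions $(\cD_\tau-1)/(x-y)^2$ and $\partial_x\partial_y\log\cD_\tau$ are holomorphic in $\tau$ for $|\tau|\le\Lambda^{-3}$. They are $O_*(1)$ there, uniformly on $I^2$.
\end{lemma}

\begin{proof}
We have $|t_k|\le\Lambda(1-1/\Lambda)^{k-1}$. This gives the holomorphy, the bound on the mixed derivative, and the estimates $\log\cD_\tau=O_*((x-y)^2)$ and $|\log\cD_\tau-\log\cD|\le1$. Since also $t_k\ge-1$, we have $\log\cD\le8\sum_k\min(1,|t_k|)/k\le16\log\Lambda+C$. We conclude with $|e^w-1|\le|w|\max(1,|e^w|)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}, assuming Theorem~\ref{main}]
Let $\ell=L/W$, and index the characters by the integer points $k\in(-L/2,L/2]^d$. By Poisson summation, $\hS(k)$ differs negligibly from $\hat f(2\pi k/\ell)$. The function $\hat f$ decays rapidly and satisfies
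\[
\hat f(t)=1-D|t|^2+O(|t|^4),\qquad -1+c\le\hat f(t)\le1-c\min(1,|t|^2).
\]
Thus $\sum|\hS|=O(\ell^d)$, the gap is at least $c\ell^{-2}$, and $\Tr S\ge c\ell^d$. Theorem~\ref{main} applies with $\delta=\delta_0$, and \eqref{nu} makes the test function admissible.

We use the variables $a=\cN(x)$, $a'=\cN(y)$ and $s=a'-a$. Only points $x,y=E+O(\ell^{-2})$ matter. Since $g\asymp N\ell^{-2}$, an error $O(N^{-2})$ is $o(g^{-2})$. From \eqref{series},
\[
\partial_\theta\partial_{\theta'}\log\cD=2\,\Re\sum_\pm\sum_{k\ne0}\frac{e^{i(\theta\pm\theta')}\hS(k)}{(1-e^{i(\theta\pm\theta')}\hS(k))^2}.
\]
In the terms with the plus sign, and in those with $|k|>\ell$, the denominators are bounded below. These terms contribute $O(\ell^d)=o(\ell^4)$. The other terms are $O(\ell^4|k|^{-4})$, which is summable. Moreover $d\theta/da=-(1+o(1))4\pi^2D/(\ell^2g)$, so for fixed $k$
\[
1-e^{i(\theta-\theta')}\hS(k)=4\pi^2D\ell^{-2}\bigl(|k|^2-is/g+o(1)\bigr).
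\]
Dominated convergence gives, uniformly,
\[
\partial_a\partial_{a'}\log\cD=\frac2{g^2}\,\Re\sum_{k\ne0}\frac1{(|k|^2-is/g)^2}+o(g^{-2})=-\frac{d^2}{ds^2}\log\cP_d(s/g)+o(g^{-2}).
\]
The function $\log\cD$ is symmetric and vanishes on the diagonal. Integrating over $[a,a']^2$ therefore gives $\cD=\cP_d(s/g)+o(s^2/g^2)$.

Finally, $\alpha$ and $\nu(x)\nu(y)(x-y)^2/s^2$ are both $1+O((x-y)^2)$, the latter by \eqref{nu}. Substitution in \eqref{defR} gives $R(x,y)/(\nu(x)\nu(y))=R_g(s)+o(g^{-2})$.
\end{proof}

\section{The bulk of Gaussian divisible band matrices}

Let $V$ be a GUE matrix with $\E|V_{ab}|^2=1/N$, independent of $H$, and put
\[
H_\tau=rH+\sqrt\tau\,V,\qquad r=\sqrt{1-\tau}.
\]
In this section $\Lambda^{-33}\le\tau\le\Lambda^{-32}$. We denote by $U$ the complex neighborhood of $I$ of width $c\tau$. The small constant $c$ is decreased whenever we apply Cauchy's estimate.

\begin{proposition}\label{div}
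There is a holomorphic function $\nu_\tau=N\rsc+O_*(1/N)$ on $U$, real on $I$, such that \eqref{one} and \eqref{two} hold for the eigenvalues of $H_\tau$, with $\nu_\tau$ and $\cD_\tau$ in place of $\nu$ and $\cD$.
\end{proposition}

\subsection{Reminder on the deformed GUE}
Let $y_1,\dots,y_N$ be the eigenvalues of $rH$, and set
\[
F_x(z)=\frac{(z-x)^2}{2\tau}+\frac1N\sum_i\log(z-y_i),\qquad m_H(z)=\frac1N\sum_i\frac1{z-y_i}.
\]
By Br\'ezin and Hikami \cite{BH} and Johansson \cite{Joh}, the eigenvalues of $H_\tau$ form, given $H$, a determinantal process with kernel
\begin{equation}\label{kernel}
K(x,y)=\frac N{\tau(2\pi i)^2}\oint dz\int dw\;\frac{e^{N(F_y(w)-F_x(z))}}{w-z}.
\end{equation}
The $z$ contour goes counterclockwise around the $y_i$. The $w$ contour is an upward vertical line to its right.

We next fix a good event. Write $H=H^\circ+\xi\,\mathrm{Id}$ with $\xi=\av H$. The variable $\xi$ is Gaussian with variance $\Tr S/N^2$. It is independent of $H^\circ$, because $S$ has constant diagonal. Let $m_r(z)=m(z/r)/r$. By Lemma~\ref{lin}(i), a net argument and the bound on $\|H\|$, with overwhelming probability
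\begin{equation}\label{good}
\sup_{|\Im z|\ge\tau^2/2}|m_H(z)-m_r(z)|=O_*(1/N).
\end{equation}
If $|\xi|\le\Lambda/N$, then \eqref{good} for $H$ is equivalent to \eqref{good} for $H^\circ$, up to a change of constants. Let $\Omega$ be the overwhelming event that $|\xi|\le\Lambda/N$ and that $H^\circ$ satisfies \eqref{good}. We work on $\Omega$, and write $\E_\Omega$ for the expectation conditioned on it.

By Cauchy's estimate, $m_H'=m_r'+O_*(1/N)$ for $|\Im z|\ge\tau^2$. Since $\tau F_x''=1+\tau m_H'$, we have
\begin{equation}\label{convex}
\tau F_x''(z)=1+O(\sqrt\tau)
\end{equation}
when $|\Im z|\ge c\tau$, and also on the two half-strips $\{\pm\Im z\ge\tau^2,\ \operatorname{dist}(\Re z,I)\le\kappa/2\}$.

For $x\in U$, the deterministic critical points are
\[
w_\pm(x)=x-\tau e^{\mp i\theta}=e^{\pm i\theta}+r^2e^{\mp i\theta}.
\]
They satisfy $m_r(w_\pm)=e^{\mp i\theta}$ and $\pm\Im w_\pm\asymp\tau$. By \eqref{good} and \eqref{convex}, $F_x$ has exactly one critical point $z_\pm(x)$ in each half-strip. It is holomorphic in $x$, and $z_\pm=w_\pm+O_*(1/N)$. For signs $\sigma,\sigma'$, define
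\[
k^0_{\sigma\sigma'}(x,y)=\frac{\sqrt{w_\sigma'(x)}\sqrt{w'_{\sigma'}(y)}}{w_\sigma(x)-w_{\sigma'}(y)},
\]
with the square roots close to $1$. The function $(x-y)k^0_{\sigma\sigma}$ is close to $1$ on $U^2$. It is symmetric and equals $1$ on the diagonal, so it is $1+O_*(|x-y|^2)$.

\subsection{Expansion of the correlation kernel}
The linear statistic that drives the expansion is
\begin{equation}\label{defX}
X(x)=-\frac N{2\pi i}\sum_{\sigma=\pm}\sigma\,w_\sigma'(x)\,(m_H-\E m_H)(w_\sigma(x)).
\end{equation}
It is centered, real for real $x$, and $O_*(1)$ on $\Omega$.

\begin{lemma}\label{ker}
On $\Omega$ there is a holomorphic function $\Phi$ on $U$, real on $I$, with
\begin{equation}\label{phase}
\Phi'=N\rsc+X+O_*(1/N),
\end{equation}
and such that, after a conjugation, $K=\sum_{\sigma,\sigma'}K_{\sigma\sigma'}$ on $I^2$ up to a negligible error. Here
\[
K_{\sigma\sigma'}(x,y)=\frac\sigma{2\pi i}\,e^{i\pi(\sigma\Phi(x)-\sigma'\Phi(y))}\,k_{\sigma\sigma'}(x,y),
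\]
the functions $(x-y)k_{\sigma\sigma}$ and $k_{\sigma,-\sigma}$ are holomorphic on $U^2$, and
\begin{equation}\label{kest}
k_{\sigma\sigma}=k^0_{\sigma\sigma}\bigl(1+O_*(|x-y|^2/N)\bigr),\qquad k_{\sigma,-\sigma}=k^0_{\sigma,-\sigma}+O_*(1/N).
\end{equation}
\end{lemma}

\begin{proof}
We first remove the pole in \eqref{kernel}. Put
\[
Q(z,w)=1-\frac\tau N\sum_i\frac1{(z-y_i)(w-y_i)},
\]
so that $\tau(F_y'(w)-F_x'(z))=(w-z)Q(z,w)+x-y$. A common translation of both contours does not change \eqref{kernel}. Differentiating in this translation gives
\begin{equation}\label{nopole}
(x-y)K(x,y)=-\frac N{\tau(2\pi i)^2}\oint dz\int dw\;e^{N(F_y(w)-F_x(z))}Q(z,w).
\end{equation}
The integrand is entire in $w$, so the contours may now cross.

For real $x,y$ we choose the contours as follows.
\begin{itemize}
\item The $z$ contour consists of the horizontal lines through $z_\pm(x)$. By \eqref{convex},
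\[
\Re F_x(z_\pm(x)+a)\ge\Re F_x(z_\pm(x))+a^2/(4\tau)\qquad(a\in\mathbb R).
\]
\item The $w$ contour is the vertical line through $z_\pm(y)$. Where $|\Im w|\ge\tau^2$, \eqref{convex} gives
\[
\Re F_y(w)\le\Re F_y(z_\pm(y))-(|\Im w|-\Im z_+(y))^2/(4\tau).
\]
The last term is at least $c\tau$ when $|\Im w|=\tau^2$. Closer to the real axis, cancel each denominator $w-y_i$ of $Q$ against $\prod_j(w-y_j)$. Each remaining factor $|w-y_j|$ is at most its value at height $\tau^2$, and the real part of the quadratic term of $F_y$ increases by at most $\tau^3/2$. So this piece of the line is smaller than the saddle value by a factor $N^Ce^{-cN\tau}$.
\end{itemize}

It remains to consider $z=z_\sigma(x)+a$ and $w=z_{\sigma'}(y)+ib$ with $|a|,|b|\le c\tau$. Set $P_\sigma(x)=NF_x(z_\sigma(x))$, using principal logarithms, and
\[
J_{\sigma\sigma'}(x,y)=\frac N{2\pi\tau}\iint_{[-c\tau,c\tau]^2}h\,Q(z,w)\,da\,db,\qquad h=e^{NF_y(w)-P_{\sigma'}(y)-NF_x(z)+P_\sigma(x)} .
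\]
The orientations are $dz=-\sigma\,da$ and $dw=i\,db$. Hence
\begin{equation}\label{four}
(x-y)K(x,y)=\sum_{\sigma,\sigma'}\frac\sigma{2\pi i}e^{P_{\sigma'}(y)-P_\sigma(x)}J_{\sigma\sigma'}(x,y)+O\bigl(e^{\Re P_+(y)-\Re P_+(x)-\sqrt N}\bigr).
\end{equation}

The functions $J_{\sigma\sigma'}$ are holomorphic on $U^2$, where $|h|\le e^{-N(a^2+b^2)/(4\tau)}$ still holds. Apply Laplace's method. The terms of order $N^{-1/2}$ are odd in $(a,b)$ and integrate to zero. We have $\tau F_x''(z_\sigma)=1/z_\sigma'$, and $Q=(x-y)/(z_\sigma(x)-z_{\sigma'}(y))$ at the critical points. Since $z_\sigma-w_\sigma$ and its derivative are $O_*(1/N)$, we find
\begin{equation}\label{laplace}
J_{\sigma\sigma'}=(x-y)k^0_{\sigma\sigma'}+O_*(1/N)\qquad\text{on }U^2.
\end{equation}

On the diagonal we can be much more precise. For $x=y\in U$,
\[
J_{\sigma\sigma'}(x,x)=\frac1{2\pi}\iint\frac{(\partial_a-i\partial_b)h}{w-z}\,da\,db .
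\]
Integrate by parts; the boundary terms are $O(e^{-\sqrt N})$. If $\sigma\ne\sigma'$, the operator $\partial_a-i\partial_b$ annihilates $1/(w-z)$. If $\sigma=\sigma'$, then $w-z=-(a-ib)$, and $(\partial_a-i\partial_b)(a-ib)^{-1}$ is $2\pi$ times the Dirac mass at the origin. Thus $J_{\sigma\sigma'}(x,x)=\delta_{\sigma\sigma'}+O(e^{-\sqrt N})$. We subtract this error from $J_{\sigma\sigma'}(x,y)$, and so assume from now on that $J_{\sigma\sigma'}(x,x)=\delta_{\sigma\sigma'}$ exactly.

The function $\chi_\sigma=\log\bigl(J_{\sigma\sigma}/((x-y)k^0_{\sigma\sigma})\bigr)$ is holomorphic, is $O_*(1/N)$, and vanishes on the diagonal. Let $\epsilon_\sigma(x)=\int_0^x(\partial_1\chi_\sigma)(u,u)\,du$. By Cauchy's estimate and Taylor's formula,
\[
\epsilon_\sigma=O_*(1/N),\qquad\chi_\sigma(x,y)=\epsilon_\sigma(x)-\epsilon_\sigma(y)+O_*(|x-y|^2/N).
\]
Define
\[
\Phi=-\frac1{2\pi i}\sum_\sigma\sigma(P_\sigma-\epsilon_\sigma),\qquad
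k_{\sigma\sigma'}=\frac{J_{\sigma\sigma'}(x,y)}{x-y}\,e^{\epsilon_{\sigma'}(y)-\epsilon_\sigma(x)} .
\]
For real arguments, complex conjugation exchanges the two signs, so $\Phi$ is real on $I$. The first estimate in \eqref{kest} holds by construction. The second follows from \eqref{laplace} and Cauchy's estimate, because $J_{\sigma,-\sigma}$ vanishes on the diagonal.

Now conjugate \eqref{four} by $\exp\Re(P_+-\epsilon_+)$. The remainder is $O(e^{-\sqrt N})$ and vanishes on the diagonal. Its second derivatives are bounded by a power of $N$, as one sees by differentiating \eqref{nopole} with the contours fixed. By interpolation its first derivatives are negligible, and we may divide by $x-y$.

Finally, $z_\sigma$ is a critical point, so $P_\sigma(x)=NF_x(w_\sigma(x))+O_*(1/N)$. Differentiating,
\[
P_\sigma'(x)=Ne^{-i\sigma\theta}+Nw_\sigma'(x)(m_H-m_r)(w_\sigma(x))+O_*(1/N).
\]
By Lemma~\ref{lin}(i) we may replace $m_r$ by $\E m_H$. This proves \eqref{phase}.
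\end{proof}

\subsection{The conditional correlation functions}
By Lemma~\ref{ker}, up to a negligible error,
\[
K(x,x)=\Phi'(x)+K_{+-}(x,x)+K_{-+}(x,x).
\]
Therefore $K(x,x)K(y,y)-K(x,y)K(y,x)$ is a sum of terms with factors $e^{2\pi i(j\Phi(x)+j'\Phi(y))}$, where $j,j'\in\{-1,0,1\}$. We call a term \emph{rapid} if $j+j'\ne0$. The terms $K_{\sigma,-\sigma}(x,x)$ of the one-point function are also called rapid.

\begin{lemma}\label{rapid}
For $x,y\in I$ with $|x-y|\ge N^{-10}$, every rapid term has negligible expectation under $\E_\Omega$.
\end{lemma}

\begin{proof}
Fix $H^\circ$. The effect of $\xi$ is to translate all the $y_i$ by $r\xi$. Each term is built from the functions $P_\sigma$ and $J_{\sigma\sigma'}$, whose construction commutes with translations. So it equals the same term for $H^\circ$, evaluated at $(x-r\xi,y-r\xi)$. In particular it extends holomorphically to $|\xi|\le c\tau$.

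In a rapid term, $j$ and $j'$ are not of opposite signs. By \eqref{phase}, $\Re\Phi'\ge cN$ on $U$. On one side of the real axis the term is therefore bounded by $N^Ce^{-c_1N|\Im\xi|}$, with $c_1>0$.

We integrate it against the Gaussian weight $e^{-N^2\xi^2/(2\Tr S)}$ over $[-\Lambda/N,\Lambda/N]$. Move this segment to that side by the distance $c_1\Tr S/N$. The new segment contributes at most $N^Ce^{-c_1^2\Tr S/2}$, and the two vertical sides at most $N^Ce^{-\Lambda/2}$. Both are negligible, by \eqref{A3}.
\end{proof}

In the remaining terms we replace $k$ by $k^0$. By \eqref{kest}, this costs $O_*(1/N)$. Write $w_1=w_+(x)$ and $w_2=w_+(y)$. The terms that are not rapid then add up to
\begin{equation}\label{slow}
\Phi'(x)\Phi'(y)+B(x,y)+A(x,y)\cos2\pi(\Phi(x)-\Phi(y))+O_*(1/N),
\end{equation}
where
\begin{align*}
B&=-\frac1{4\pi^2}\sum_{\sigma,\sigma'}\sigma\sigma'(k^0_{\sigma\sigma'})^2=-\frac1{2\pi^2}\,\partial_x\partial_y\log\Bigl|\frac{w_1-w_2}{w_1-\bar w_2}\Bigr|,\\
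A&=\frac{|w_1'w_2'|}{2\pi^2}\Bigl(\frac1{|w_1-w_2|^2}+\frac1{4\,\Im w_1\Im w_2}\Bigr)=\frac{|w_1'w_2'|\,|w_1-\bar w_2|^2}{8\pi^2\,\Im w_1\Im w_2\,|w_1-w_2|^2}.
\end{align*}
The first part of $A$ comes from $-K_{++}(x,y)K_{--}(y,x)$ and its conjugate. The second comes from $K_{+-}(x,x)K_{-+}(y,y)$ and its conjugate. Note that $A=O_*((x-y)^{-2})$.

\subsection{The role of the diffusion modes}
We now average \eqref{slow} over $H$. Define $\nu_\tau=\E_\Omega\Phi'$, and let $\cN_\tau$ be a primitive of it. By \eqref{phase}, $\nu_\tau=N\rsc+O_*(1/N)$ on $U$. Put $u_1=re^{-i\theta}$, $u_2=re^{-i\theta'}$ and
\[
\mathcal Z=\exp\Bigl(-2\sum_{k\ge1}\frac{r^{2k}}k(\sin k\theta-\sin k\theta')^2\Bigr)=\frac{\tau^2|1-u_1u_2|^2}{|1-u_1\bar u_2|^2\,|1-u_1^2|\,|1-u_2^2|}.
\]
This is the factor that the mode $q=0$ would contribute to $\cD_\tau$.

\begin{lemma}\label{aver}
For $x,y\in I$ with $|x-y|\ge N^{-10}$,
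\begin{align*}
\E_\Omega\Phi'(x)\Phi'(y)&=\nu_\tau(x)\nu_\tau(y)+\frac1{4\pi^2}\partial_x\partial_y\log(\mathcal Z\cD_\tau)+O_*(1/N),\\
\E_\Omega e^{2\pi i(\Phi(y)-\Phi(x))}&=e^{2\pi i(\cN_\tau(y)-\cN_\tau(x))}\,\mathcal Z\cD_\tau+O_*((x-y)^2/N).
\end{align*}
\end{lemma}

\begin{proof}
We have $Nm_H(w)=\Tr G(w/r)/r$ and $m(w_+(x)/r)=u_1$. So Lemma~\ref{lin}(ii) gives
\begin{equation}\label{covX}
\E X(x)X(y)=\frac1{\pi^2}\partial_x\partial_y\sum_{k\ge1}\frac{r^{2k}\Tr S^k}k\sin k\theta\sin k\theta'+O_*(1/N)
\end{equation}
on all of $I^2$. With \eqref{phase}, this is the first formula.

Let $Z=2\pi\int_x^yX$, and let $v$ be its variance. Integrating \eqref{covX} gives
\[
v=-2\log(\mathcal Z\cD_\tau)+O_*((x-y)^2/N),
\]
and the main term is nonnegative.

To compare $Z$ with a Gaussian variable, we use the argument behind Chatterjee's second order Poincar\'e inequality \cite{Ch}. View $Z$ as a function of a standard Gaussian vector $\omega$. Its gradient is $O_*(|x-y|)$ and its Hessian has operator norm $O_*(|x-y|/N)$, everywhere. With $\omega'$ an independent copy, set
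\[
T(\omega)=\int_0^1\nabla Z(\omega)\cdot\E'\nabla Z\bigl(t\omega+\sqrt{1-t^2}\,\omega'\bigr)\,dt .
\]
Gaussian interpolation gives $\E Z\phi(Z)=\E T\phi'(Z)$ for smooth Lipschitz $\phi$, and in particular $\E T=v$. The function $T$ is $O_*((x-y)^2/N)$-Lipschitz, so the Poincar\'e inequality gives $\E|T-v|=O_*((x-y)^2/N)$. Hence, for $0\le t\le1$,
\[
\frac d{dt}\E e^{itZ}=-tv\,\E e^{itZ}+O_*((x-y)^2/N).
\]
It follows that $\E e^{iZ}=\mathcal Z\cD_\tau+O_*((x-y)^2/N)$.

On $\Omega$ we have $2\pi\int_x^y(\Phi'-\nu_\tau)=Z+Y$, with $Z=O_*(|x-y|)$ and $Y=O_*(|x-y|/N)$. Also $\E_\Omega Y=-\E_\Omega Z$ is negligible. Therefore
\[
\E_\Omega\bigl(e^{i(Z+Y)}-e^{iZ}\bigr)=i\,\E_\Omega Y+i\,\E_\Omega[(e^{iZ}-1)Y]+O(\E_\Omega Y^2)=O_*((x-y)^2/N).
\]
This proves the second formula.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{div}]
The complement of $\Omega$ contributes negligibly. Formula \eqref{one} follows from Lemmas~\ref{ker} and~\ref{rapid}. For \eqref{two} we may discard the strip $|x-y|<N^{-10}$, since by Lemmas~\ref{ker} and~\ref{Dan} both densities are $O_*(N^2)$.

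Outside the strip, apply Lemma~\ref{aver} to \eqref{slow}. Write $s_\pm=|\sin\frac{\theta\pm\theta'}2|$. The formula for $w_+$ gives
\begin{gather*}
|w_1-w_2|=2s_-|1-u_1u_2|,\qquad |w_1-\bar w_2|=2s_+|1-u_1\bar u_2|,\\
\Im w_1=\tau\sin\theta,\qquad |w_1'|=\frac{|1-u_1^2|}{2\sin\theta},
\end{gather*}
and similarly for $w_2$. Moreover $|x-y|=4s_+s_-$ and $\sin\theta\sin\theta'=s_+^2-s_-^2$. The parameter $\tau$ now cancels:
\begin{align*}
A\mathcal Z&=\frac{s_+^2}{32\pi^2s_-^2\sin^2\theta\sin^2\theta'}=\frac{\alpha^2}{2\pi^2(x-y)^2},\\
B+\frac{\partial_x\partial_y\log\mathcal Z}{4\pi^2}&=-\frac1{2\pi^2}\,\partial_x\partial_y\log\frac{s_-}{s_+}=-\frac{2\alpha-1}{2\pi^2(x-y)^2}.
\end{align*}
The expectation of \eqref{slow} is thus \eqref{defR}, with $\nu_\tau$ and $\cD_\tau$, up to $O_*(1/N)$.
\end{proof}

\section{Removing the GUE component}

We now show that local statistics of $H_\tau$ vary slowly enough in $\tau$ to be extrapolated to $\tau=0$. This plays the part of the reverse heat flow of \cite{EPRSY}. The observation that flat eigenvectors make the first derivative in $\tau$ small is due to Xu, Yang, Yau and Yin \cite{XYYY}. We need derivatives of every order.

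\begin{proposition}\label{deriv}
For an admissible $\varphi$, let $\mathcal F(\tau)$ be the left-hand side of \eqref{one} or \eqref{two} for the matrix $H_\tau$. For every fixed $n$, we have $\mathcal F^{(n)}(\tau)=O(N^3\Lambda^{32n})$ uniformly on $[0,1/2]$.
\end{proposition}

\subsection{An estimate for the eigenvectors}
Set $\eta=\Lambda^{10}/N$. Cover $[-6,6]$ by consecutive intervals of length $\eta$, and let $\Pi_i$ be the corresponding spectral projections of $H$. By \eqref{local}, with overwhelming probability they add up to the identity and have rank at most $C\Lambda^{10}$.

The next lemma is a form of eigenstate thermalization. Its proof adapts the argument of Cipolloni, Erd\H os and Schr\"oder \cite{CES} for Wigner matrices; see \cite{ER} for sharper bounds on one-dimensional bands.

\begin{lemma}\label{eth}
Under \eqref{A12}, we have $\max_{i,j}\max_{q\ne0}\|\Pi_ie_q\Pi_j\|_F^2\prec\Lambda^{21}/N$.
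\end{lemma}

\begin{proof}
Suppose that $\max\|\Pi_ie_q\Pi_j\|_F\prec\beta$ for a deterministic $\beta\ge N^{-1/2}$, and put $\vartheta=\beta^2/(N\eta^2)$. The rank bound allows us to start from $\beta=\Lambda^5$, for which $\vartheta\le N$. We will show that $\vartheta$ can be replaced by $\Lambda+\vartheta/\Lambda$. After $O(1/\delta)$ steps we reach $\vartheta=O(\Lambda)$, which is the claim.

Consider a trace containing $k$ resolvents and $l$ nontrivial characters, with at least one resolvent between any two cyclically consecutive characters. Suppose that all spectral parameters satisfy $|\Im z|\ge\eta'$, where $\eta'\le\eta$. Insert $\sum_i\Pi_i$ in each block of consecutive resolvents. A block $\mathcal G$ of $j$ resolvents satisfies $\sum_i\|\mathcal G\Pi_i\|\le C(\eta')^{-j}\log N$. Each factor $\Pi_ie_q\Pi_{i'}$ has operator norm at most $1$ and Frobenius norm $\prec\beta$. By H\"older's inequality,
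\begin{equation}\label{chain}
\text{the trace is}\ \prec\ (\eta')^{-k}\times
\begin{cases}\Lambda^{10}&\text{if }l=0,\\ \Lambda^5\beta&\text{if }l=1,\\ \beta^{l'}&\text{if }l\ge l'\ge2.\end{cases}
\end{equation}
The exceptional event does not depend on the spectral parameters. In the rest of this proof, $|\Re z|\le10$, $|\Im z|=\eta'=\eta$ and $q\ne0$.

We use \eqref{IBP} in the following way. Let $T=\av{B_j}$. Suppose that $\gamma T=\mathcal E+Y_j$, where $\gamma$ is deterministic with $|\gamma|\ge1/\Lambda$. Suppose also that $\mathcal E\prec\epsilon$ and $\mathcal V_j(T),\mathcal V_j(\bar T)\prec\epsilon^2$. Take $\Psi=T^{n-1}\bar T^n$. All quantities are deterministically bounded by powers of $N$, so
\[
\Lambda^{-1}\E|T|^{2n}\le N^{o(1)}\bigl(\epsilon\,\E|T|^{2n-1}+\epsilon^2\,\E|T|^{2n-2}\bigr)
\]
up to a negligible term. The inequalities of H\"older and Markov then give $T\prec\Lambda\epsilon$.

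First take $T=\av{Ge_q}$. By \eqref{chain}, $\av{Ge_p}\prec\beta\Lambda^{-5}$ for all $p\ne0$. In \eqref{I1}, replace $\av G$ by $m$ in the terms $p=0$ and $p=-q$, and move these terms to the left. This gives $\gamma=1/m-m\hS(q)$, and $|\gamma|\ge1/\Lambda$ by \eqref{A12}. By \eqref{local},
\[
\mathcal E\prec\Lambda\cdot\Lambda^{-9/2}\cdot\beta\Lambda^{-5}.
\]
The traces in $\mathcal V_1$ contain three resolvents and at least two nontrivial characters, since $e_{p+q}$ and $e_{-p}$ cannot both be trivial. Thus $\mathcal V_1\prec\Lambda(N\eta)^{-3}\beta^2$. We may take $\epsilon=\beta\Lambda^{-8}$, and we obtain
\begin{equation}\label{oneG}
\av{Ge_q}\prec\beta\Lambda^{-7}.
\end{equation}

Next take $T=\av{G_1e_qG_2e_{-q}}$. In \eqref{I2}, treat in the same way the term $p=0$ of the first sum and the term $p=q$ of the second. This gives $\gamma=1/m(z_1)-m(z_2)\hS(q)$. The other terms are bounded as follows.
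\begin{itemize}
\item We have $\av{G_2}\prec1$.
\item Two terms contain $\av{G_1e_qG_2}$. By \eqref{chain} and \eqref{oneG}, they are
\[
\prec\frac{\Lambda^5\beta}{N\eta^2}\cdot\beta\Lambda^{-7}=\vartheta\Lambda^{-2}.
\]
\item By \eqref{local} and \eqref{chain}, all remaining errors add up to $\prec\Lambda\cdot\Lambda^{-9/2}\vartheta$.
\end{itemize}
The traces in $\mathcal V_2$ contain five resolvents and at least four nontrivial characters. Thus $\mathcal V_2\prec\Lambda N^{-3}\eta^{-5}\beta^4=\vartheta^2\Lambda^{-9}$. We may take $\epsilon=1+\vartheta\Lambda^{-2}$, and we obtain $T\prec\Lambda+\vartheta/\Lambda$.

Finally, let $z_i$ lie at height $\eta$ above the midpoint of the $i$th interval. Then $\Pi_i\le-2\eta\,\Im G(z_i)$, so
\[
\|\Pi_ie_q\Pi_j\|_F^2\le4N\eta^2\av{\Im G(z_i)\,e_q\,\Im G(z_j)\,e_{-q}}\prec N\eta^2(\Lambda+\vartheta/\Lambda).\qedhere
\]
\end{proof}

\subsection{The derivatives in $\tau$}

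\begin{proof}[Proof of Proposition~\ref{deriv}]
The matrix $H_\tau$ is Gaussian with variances $(1-\tau)S_{ab}+\tau/N$, and these satisfy \eqref{A12}. So \eqref{chain} holds for $H_\tau$ with $\beta^2=\Lambda^{21}/N$, uniformly in $\tau$. Gaussian interpolation gives $\frac{d^n}{d\tau^n}\E\Psi(H_\tau)=\E(\mathcal L^n\Psi)(H_\tau)$, where
\[
\mathcal L=\frac12\sum_{a,b}\Bigl(\frac1N-S_{ab}\Bigr)\partial_{ab}\partial_{ba}=-\frac1{2N}\sum_{q\ne0}\hS(q)\sum_{a,b}e_q(a)e_{-q}(b)\,\partial_{ab}\partial_{ba}.
\]
The mode $q=0$ is absent.

Let $\Psi=\Tr G(z_1)\Tr G(z_2)$, with $\eta'=\min_j|\Im z_j|\le1/N$. One application of $\mathcal L$ either splits a trace in two or merges two traces. It adds two resolvents and two nontrivial characters, and each new character has a resolvent on either side. Consequently $\mathcal L^n\Psi$ is a linear combination of products of at most $n+2$ traces, containing in total $2n+2$ resolvents and $2n$ nontrivial characters. The absolute values of the coefficients add up to $O((\Lambda/N)^n)$. By \eqref{chain},
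\[
\mathcal L^n\Psi\prec\Bigl(\frac\Lambda N\Bigr)^n(\eta')^{-2n-2}\beta^{2n}\Lambda^{10(n+2)}=N^2\Lambda^{32n+20}(N\eta')^{-2n-2}.
\]
On the exceptional event we use the trivial bound $N^{C_n}(N\eta')^{-2n-2}$. Hence
\begin{equation}\label{Ln}
\E\mathcal L^n\Psi=O\bigl(N^3\Lambda^{32n}(N\eta')^{-2n-2}\bigr).
\end{equation}
The same bound holds for $\Psi=\Tr G(z_1)$.

Now apply the Helffer--Sj\"ostrand formula in each variable of $\varphi$. Use an almost analytic extension of order $2n+2$, cut off at height $1/N$. Since $\varphi$ is admissible, this gives
\[
\varphi(x,y)=\int\frac{d\mu(z_1,z_2)}{(z_1-x)(z_2-y)},\qquad\int\prod_{j=1,2}(N|\Im z_j|)^{-2n-2}\,d|\mu|=O(1),
\]
with $\mu$ supported where $|\Im z_j|\le1/N$. Integrating \eqref{Ln} against $\mu$ bounds the $n$th derivative of $\E\sum_{i,j}\varphi(\lambda_i,\lambda_j)$. The formula in one variable treats \eqref{one} and the diagonal terms $\sum_i\varphi(\lambda_i,\lambda_i)$.
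\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $n=\lceil8/\delta\rceil$. For $1\le j\le n$, set $\tau_j=j\Lambda^{-33}$ and $c_j=(-1)^{j+1}\binom nj$, so that $\sum_jc_j=1$. The usual bound on an $n$th finite difference, together with Proposition~\ref{deriv}, gives
\begin{equation}\label{extra}
\Bigl|\mathcal F(0)-\sum_jc_j\mathcal F(\tau_j)\Bigr|\le\Lambda^{-33n}\sup|\mathcal F^{(n)}|=O(N^{-5}).
\end{equation}
For large $N$, Proposition~\ref{div} applies to every $\tau_j$. Define $\nu=\sum_jc_j\nu_{\tau_j}$. Then \eqref{nu} follows from Cauchy's estimate, and \eqref{one} follows from \eqref{extra}.

Let $R_j$ be the function \eqref{defR} built from $\nu_{\tau_j}$ and $\cD_{\tau_j}$. To prove \eqref{two}, it remains to check that
\begin{equation}\label{last}
\sum_jc_jR_j=R+O_*(1/N)\qquad\text{on }I^2.
\end{equation}
The differences $d_j=\nu_{\tau_j}-\nu$ are $O_*(1/N)$ and satisfy $\sum_jc_jd_j=0$. This gives
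\[
\sum_jc_j\nu_{\tau_j}(x)\nu_{\tau_j}(y)=\nu(x)\nu(y)+O_*(N^{-2}).
\]
Put $\phi=2\pi\int_x^y\nu$ and $\phi_j=2\pi\int_x^yd_j=O_*(|x-y|/N)$. By Lemma~\ref{Dan}, $\cD_{\tau_j}=1+O_*((x-y)^2)$, and therefore
\[
\cD_{\tau_j}\cos(\phi+\phi_j)=\cD_{\tau_j}\cos\phi-\phi_j\sin\phi+O_*((x-y)^2/N).
\]
The terms $\phi_j\sin\phi$ cancel in the sum over $j$.

Finally, apply the finite difference bound to the two functions of Lemma~\ref{Dan}. By Cauchy's estimate, their $n$th derivatives in $\tau$ are $O_*(\Lambda^{3n})$ on $[0,\tau_n]$. Hence
\[
\sum_jc_j\cD_{\tau_j}=\cD+O((x-y)^2/N),\qquad\sum_jc_j\,\partial_x\partial_y\log\cD_{\tau_j}=\partial_x\partial_y\log\cD+O(1/N).
\]
This proves \eqref{last}, and with it the theorem. \qed

\end{document}
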